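\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\B}{\mathcal B}
\newcommand{\BA}{\mathfrak B}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathcal Z}
\newcommand{\E}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Factorizable Vectors in Complete Boolean Algebras\\ of Type I Factors and the Lindblad Form\\ of Quantum Dynamical Semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent AMS Classification: 81S25, 46L10, 46L55

\bigskip
\noindent{\bf Abstract.} Every complete Boolean algebra of type I factors on a separable Hilbert space is shown to have a factorizable vector, and hence to be the product of a discrete tensor product and a Fock space. This completes the classification begun by Araki and Woods in 1966. The same method shows that a conservative quantum dynamical semigroup has a Lindblad decomposition if and only if no open set of times carries a type III factor in its noise.

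\section{Introduction}

A quantum dynamical semigroup (q.d.s.) is a w$^*$-continuous semigroup $\T=(\T_t)_{t\ge0}$ of normal completely positive contractions of $\B(h)$, where $h$ is a separable Hilbert space. It is called \emph{conservative} when $\T_t(I)=I$. The generators met in applications have the formal Lindblad expression
\begin{equation}\label{lind}
\mathcal L(X)=G^*X+XG+\sum_{\ell\ge1}L_\ell^*XL_\ell ,
\end{equation}
where $G$ generates a contraction semigroup in $h$. Davies \cite{Da77} associated a minimal q.d.s.\ with \eqref{lind}, and Chebotarev and Fagnola \cite{CF} gave conditions for its conservativity. These results start from $G$ and $L_\ell$. The problem of describing the generator of an arbitrary q.d.s.\ is recalled as open in \cite{CF} and \cite{SHW}.

Formula \eqref{lind} reflects an assumption on the environment. A conservative q.d.s.\ can always be dilated by means of a \emph{noise}, that is, a Hilbert space which splits into a tensor product whenever the time axis is cut into intervals (see \cite{Bh}, \cite{Ar}). In quantum stochastic calculus the noise is a Boson Fock space \cite{Pa}. The operator $G$ then describes the evolution while the noise stays in the vacuum, and the $L_\ell$ describe the emission of one quantum. A general noise, however, need not be a Fock space, and it may have no vacuum at all (see \cite{Po}, \cite{TV}, \cite{Ts03}, \cite{Li}). One would like to know which intrinsic property forces the Fock structure.

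Araki and Woods \cite{AW66} studied this question in 1966. The property they considered is \emph{completeness}: the space splits over every element of a complete Boolean algebra, for instance over all measurable sets of times. They classified the atomic case. In the nonatomic case they obtained a Fock space under the additional hypothesis that the factorizable vectors, which play the role of vacua, are total. They left open whether this hypothesis is needed.

Tsirelson \cite{Ts14} removed it for factorizations given by independent $\sigma$-fields, thereby solving a problem of Feldman \cite{Fe}. Vidmar \cite{Vi} removed it for all factorizations that possess at least one factorizable vector, which settled a conjecture of \cite{AW66}. In both works a factorizable vector is given in advance. To our knowledge, its existence has remained open.

The following results are proved here.
\begin{enumerate}
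\item Every complete Boolean algebra of type I factors on a separable Hilbert space has a factorizable vector (Theorem \ref{exist}). Consequently the two constructions of Araki and Woods exhaust all such algebras (Theorem \ref{main}).
\item An $E_0$-semigroup is of type III in the sense of Powers and Arveson if and only if some bounded open set of times carries a factor of type III (Theorem \ref{III}). Such factors were found for particular families of examples by Izumi and Srinivasan (see \cite{IS08}, \cite{IS10}).
\item A conservative q.d.s.\ has a Lindblad decomposition if and only if certain maps on $\B(h\otimes h)$, computed from $\T$ alone, admit a subharmonic operator (Theorem \ref{qds}).
\end{enumerate}

The proofs use two copies of the Hilbert space and the unitaries which exchange one tensor factor between the copies. Completeness makes these unitaries depend continuously on the factor (Section 2). A vector which they almost fix is close to a product vector, uniformly in the number of factors. This is the \emph{product test} of quantum information theory, whose soundness is due to Harrow and Montanaro \cite{HM}. A weak limit of these product vectors is factorizable (Section 3). The passage from one factorizable vector to a total set is the theorem of \cite{Vi}. In Section 4 we include a short proof of it, based on an idea of \cite{Ts14}. The applications 2 and 3 are given in Section 5.

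\section{Boolean algebras of type I factors}

Let $h$ be a complex separable Hilbert space, with scalar product linear in the second variable. The commutant of a von Neumann algebra $R$ is denoted by $R'$, and the von Neumann algebra generated by a family $(R_i)$ by $\bigvee_iR_i$.

\begin{definition}
A \emph{Boolean algebra of type I factors} on $h$ is a set $\BA$ of type I factors on $h$ which contains $\mathbb CI$ and $\B(h)$ and is a Boolean algebra for the operations $\cap$, $\vee$ and $R\mapsto R'$. It is \emph{complete} if $\bigvee_iR_i\in\BA$ for every family $(R_i)$ in $\BA$.
\end{definition}

We denote the elements of $\BA$ by $x,y,z$, and write $R(x)$ when $x$ is regarded as an algebra of operators. The symbols $0$, $1$, $\wedge$, $\setminus$, $\triangle$ have their Boolean meaning. A \emph{partition} of $x$ is a finite family of disjoint elements with join $x$. We recall that:

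a) Disjoint elements commute. A partition $x_1,\dots,x_n$ of $1$ therefore gives a decomposition $h=h_{x_1}\otimes\dots\otimes h_{x_n}$ in which $R(x_i)=\B(h_{x_i})$.

b) The elements $y\le x$ form a Boolean algebra of type I factors on $h_x$.

c) If $\BA$ is complete, then $y\wedge\bigvee_ix_i=\bigvee_i(y\wedge x_i)$, as in any complete Boolean algebra.

\begin{definition}
A nonzero vector of $h$ is \emph{factorizable} if it is an elementary tensor in $h_x\otimes h_{x'}$ for every $x\in\BA$.
\end{definition}

Equivalently, the state defined by the vector is pure on each $R(x)$. Such a vector is an elementary tensor for every partition of $1$.

There are two basic complete examples \cite{AW66}. The first is an infinite tensor product $\bigotimes_n(h_n,\Omega_n)$ with the factors $\bigvee_{n\in A}\B(h_n)$, $A\subseteq\mathbb N$. The second is the Boson Fock space $\Gamma(k)$ with the factors $\B(\Gamma(pk))\otimes I$, where $p$ runs through the projections of an abelian von Neumann algebra on $k$.

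For $x\in\BA$ let $F_x$ be the unitary operator on
\[
h\otimes h=(h_x\otimes h_{x'})\otimes(h_x\otimes h_{x'})
\]
which exchanges the two copies of $h_x$. It depends only on $x$, because the decomposition of $h$ is unique up to unitaries acting on the two factors. The operator $F_x$ is self-adjoint and belongs to $R(x)\,\bar\otimes\,R(x)$. Using the partition generated by $x$ and $y$ we find
\begin{equation}\label{group}
F_xF_y=F_{x\triangle y}.
\end{equation}
If $u\in h$ is a unit vector and $\rho$ is the density operator of its state on $h_x$, then
\begin{equation}\label{purity}
\gamma_u(x):=\ip{u\otimes u}{F_x(u\otimes u)}=\Tr\rho^2>0 .
\end{equation}

Completeness will be used through the following continuity property.

\begin{proposition}\label{cont}
Suppose that $\BA$ is complete. Let $(x_n)_{n\ge1}$ be a disjoint sequence in $\BA$ and let $z_n=\bigvee_{j>n}x_j$. Then $F_{x_n}$ and $F_{z_n}$ converge strongly to $I$.
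\end{proposition}

\begin{proof}
Put $x_0=z_0'$ and $x(A)=\bigvee_{n\in A}x_n$ for $A\subseteq\{0,1,2,\dots\}$. These sets $A$ form a compact metrizable group for the operation $\triangle$ and pointwise convergence. By \eqref{group}, the map $A\mapsto F_{x(A)}$ is a homomorphism into the unitary group of $h\otimes h$, which is a Polish group for the strong topology.

We show that its graph is closed. Suppose that $A_j\to A$ and that $F_{x(A_j)}$ converges strongly to a unitary $U$. If $Y$ belongs to $R(x_n)\otimes I$ or to $I\otimes R(x_n)$, then $F_{x(A)}YF_{x(A)}$ depends only on whether $n\in A$. Hence $UYU^*=F_{x(A)}YF_{x(A)}$ for all such $Y$. These operators generate $\B(h\otimes h)$, so $U=cF_{x(A)}$ with $|c|=1$. For a unit vector $u$ we have
\[
c\,\gamma_u(x(A))=\lim_j\gamma_u(x(A_j))\ge0,
\]
and \eqref{purity} gives $c=1$.

A homomorphism between Polish groups with closed graph is continuous (\cite{Ke}, Theorems 14.12 and 9.10). It remains to note that $\{n\}$ and $\{j:j>n\}$ both tend to the empty set.
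\end{proof}

Given $\xi\in h\otimes h$ and $\varepsilon>0$, we say that $x$ is \emph{$(\xi,\varepsilon)$-small} if $\|(F_y-I)\xi\|\le\varepsilon$ for all $y\le x$.

\begin{proposition}\label{small}
Suppose that $\BA$ is complete. Then every disjoint family of nonzero elements is at most countable. Moreover, for every $\xi$ and $\varepsilon$, there is a partition of $1$ each of whose members is an atom or is $(\xi,\varepsilon)$-small.
\end{proposition}

\begin{proof}
By Proposition \ref{cont}, all but finitely many members of a disjoint family are $(\xi,\varepsilon)$-small. If $x\ne0$, then $\dim h_x\ge2$ and $F_x\ne I$. Letting $\xi$ run through a countable dense set and $\varepsilon$ through the numbers $1/m$, we obtain the first assertion.

Now fix $\xi$ and $\varepsilon$. A nonzero element which dominates no atom dominates an infinite disjoint sequence of nonzero elements, and therefore a nonzero small element. Hence a maximal disjoint family $(x_n)$ of atoms and nonzero small elements has join $1$. If this family is finite there is nothing more to prove. Otherwise it suffices to show that $z_n=\bigvee_{j>n}x_j$ is small for some $n$.

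Suppose that no $z_n$ is small. Given $n$, choose $y\le z_n$ with $\|(F_y-I)\xi\|>\varepsilon$. Proposition \ref{cont}, applied to the sequence $(y\wedge x_j)_j$, shows that $F_{y\wedge z_m}\to I$ as $m\to\infty$. Since $F_{y\setminus z_m}=F_yF_{y\wedge z_m}$, the element $z_n\setminus z_m$ is not small when $m$ is large. Starting again from $m$ and iterating, we obtain an infinite disjoint sequence of elements none of which is small. This is a contradiction.
\end{proof}

\section{A test for factorizable vectors}

Completeness is not assumed in this section. For a partition $\pi$ of $x$ put
\[
S_\pi=\prod_{y\in\pi}\frac{I+F_y}2 .
\]
This is the projection onto the vectors fixed by $F_y$ for all $y\in\pi$. It decreases when $\pi$ is refined. The net $(S_\pi)$ therefore converges strongly to the projection $S_x$ onto the vectors fixed by $F_y$ for all $y\le x$. Expanding the product, we have for every unit vector $u$
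\begin{equation}\label{mean}
\|S_\pi(u\otimes u)\|^2=2^{-|\pi|}\sum_{\sigma\subseteq\pi}\gamma_u\Big(\bigvee_{y\in\sigma}y\Big).
\end{equation}

The next lemma is a form of the theorem of \cite{HM}. The inductive argument is that of Soleimanifar and Wright \cite{SW}. What matters for us is that the bound depends neither on $n$ nor on the dimensions.

\begin{lemma}\label{test}
Let $u$ be a unit vector in $h_1\otimes\dots\otimes h_n$. Let $S=\prod_{i=1}^n\frac12(I+F_i)$, where $F_i$ exchanges the two copies of $h_i$. Let $\omega(u)$ be the supremum of $|\ip wu|^2$ over all elementary tensors $w$ of norm one. Then
\[
\omega(u)\ge2\|S(u\otimes u)\|^2-1 .
\]
\end{lemma}

\begin{proof}
For $n=1$ both sides equal $1$. For $n>1$ take a Schmidt decomposition $u=\sum_j\lambda_j^{1/2}a_j\otimes b_j$, with orthonormal vectors $a_j\in h_1$ and $b_j\in h_2\otimes\dots\otimes h_n$. Grouping the two copies of $h_1$ together, we have
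\begin{align*}
\frac{I+F_1}2(u\otimes u)={}&\sum_j\lambda_j\,(a_j\otimes a_j)\otimes(b_j\otimes b_j)\\
&+\sum_{j<l}(\lambda_j\lambda_l)^{1/2}\,
\frac{a_j\otimes a_l+a_l\otimes a_j}{\sqrt2}\otimes\frac{b_j\otimes b_l+b_l\otimes b_j}{\sqrt2}.
\end{align*}
The vectors of $h_1\otimes h_1$ appearing here are orthonormal. Thus, with $\tilde S=\prod_{i\ge2}\frac12(I+F_i)$,
\[
\|S(u\otimes u)\|^2\le\sum_j\lambda_j^2\|\tilde S(b_j\otimes b_j)\|^2+\sum_{j<l}\lambda_j\lambda_l .
\]
Since $2\sum_{j<l}\lambda_j\lambda_l=1-\sum_j\lambda_j^2$, the induction hypothesis yields
\[
2\|S(u\otimes u)\|^2-1\le\sum_j\lambda_j^2\big(2\|\tilde S(b_j\otimes b_j)\|^2-1\big)\le\sum_j\lambda_j^2\,\omega(b_j).
\]
Testing $u$ against the vectors $a_j\otimes w$ gives $\lambda_j\omega(b_j)\le\omega(u)$. As $\sum_j\lambda_j=1$, the lemma follows.
\end{proof}

\begin{theorem}\label{local}
Let $\BA$ be a Boolean algebra of type I factors and let $x\in\BA$. If $\|S_x(u\otimes u)\|^2>1/2$ for some unit vector $u\in h$, then $h_x$ contains a factorizable vector. This is the case, in particular, if $\gamma_u(y)\ge3/4$ for all $y\le x$.
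\end{theorem}

\begin{proof}
Let $\delta=\|S_x(u\otimes u)\|^2-1/2$ and let $\pi$ be a partition of $x$. The vector $S_\pi(u\otimes u)$ is fixed by $F_x$ and by the total exchange of the two copies of $h$. By \eqref{group} it is also fixed by $F_{x'}$. We can therefore apply Lemma \ref{test} to the partition $\pi\cup\{x'\}$ of $1$ and obtain $\omega(u)\ge2\delta$. Choose a unit vector $w_\pi$, elementary for this partition, such that $|\ip{w_\pi}u|^2\ge\delta$.

Let $w$ be a weak cluster point of the net $(w_\pi)$. Then $|\ip wu|^2\ge\delta$, so $w\ne0$. Fix $y\le x$. The set
\[
\{a\otimes b:\ a\in h_y,\ b\in h_{y'},\ \|a\|\le1,\ \|b\|\le1\}
\]
is weakly compact, because $(a,b)\mapsto a\otimes b$ is weakly continuous on bounded sets. It contains $w_\pi$ as soon as $\pi$ refines $\{y,x\setminus y\}$, and hence it contains $w$.

Thus the state defined by $w$ is pure on $R(y)$ for every $y\le x$. In particular $w=a\otimes b$ with $a\in h_x$, and $a$ is factorizable. The last assertion follows from \eqref{mean}.
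\end{proof}

\section{The structure of complete Boolean algebras}

Throughout this section $\BA$ is a complete Boolean algebra of type I factors on the separable Hilbert space $h$. We can now prove the first main result.

\begin{theorem}\label{exist}
$\BA$ has a factorizable vector.
\end{theorem}

\begin{proof}
Fix a unit vector $u$, and let $x_1,\dots,x_n$ be the partition given by Proposition \ref{small} for $\xi=u\otimes u$ and $\varepsilon=1/4$. If $x_i$ is an atom, every nonzero vector of $h_{x_i}$ is factorizable. If $x_i$ is small, then $\gamma_u(y)\ge3/4$ for all $y\le x_i$, and $h_{x_i}$ contains a factorizable vector by Theorem \ref{local}.

Let $\Omega$ be the tensor product of these $n$ vectors. For every $y\in\BA$ it is elementary for the partition formed by the elements $y\wedge x_i$ and $y'\wedge x_i$. Hence it is elementary in $h_y\otimes h_{y'}$.
\end{proof}

Fix a factorizable unit vector $\Omega$. We identify $h_x$ with the subspace $R(x)\Omega$ of $h$, so that
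\[
X\Omega\otimes Y\Omega=XY\Omega\qquad(X\in R(x),\ Y\in R(y),\ x\wedge y=0).
\]
Let $Q_x\in R(x)$ be the projection acting on the factor $h_x$ as $|\Omega\rangle\langle\Omega|$. These projections commute, $Q_{x\vee y}=Q_xQ_y$, and the range of $Q_{x'}$ is $h_x$. On elementary tensors one checks that $\ip{v\otimes\Omega}{F_x(w\otimes\Omega)}=\ip v{Q_xw}$, where the tensor products are taken in $h\otimes h$. Consequently
\begin{equation}\label{QF}
2\|(I-Q_x)v\|^2=\|(I-F_x)(v\otimes\Omega)\|^2\qquad(v\in h).
\end{equation}

Identify the abelian von Neumann algebra generated by the $Q_x$ with $L^\infty(\Xi,\mu)$, where $\mu$ is a probability measure. For a partition $\pi$ of $x$ let
\[
N_\pi=\sum_{y\in\pi}(I-Q_y).
\]
This integer valued function increases when $\pi$ is refined. Its essential supremum $N(x)$ over all partitions of $x$ is therefore an increasing limit along a sequence of partitions. The spectral projections of $N(x)$ belong to $R(x)$, and
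\begin{equation}\label{add}
Q_x=1_{\{N(x)=0\}},\qquad N(x\vee y)=N(x)+N(y)\quad\text{if }x\wedge y=0 .
\end{equation}

The function $N=N(1)$ counts the quanta. Its finiteness is the counterpart of the absence of explosion for a minimal q.d.s. The random selection used to prove it comes from \cite{Ts14}.

\begin{proposition}\label{finite}
$N$ is finite almost everywhere.
\end{proposition}

\begin{proof}
Suppose not, and let $\mathbb P$ be the measure $\mu$ conditioned on $\{N=\infty\}$. We claim that whenever $\mathbb P(N(z)=\infty)>1/2$, there exists $y\le z$ such that
\begin{equation}\label{step}
\mathbb P\big(N(y)>0,\ N(z\setminus y)=\infty\big)>1/2 .
\end{equation}
Choose first $\theta>0$, then an integer $m$, and then a partition $\pi$ of $z$, in such a way that
\[
\mathbb P\big(N(z)=\infty,\ N_\pi\ge m\big)-\theta-(1-\theta)^m>1/2 .
\]
Select the members of $\pi$ independently with probability $\theta$, and let $y$ be the join of those selected. Consider a point of $\Xi$ where $N(z)=\infty$ and $N_\pi\ge m$. At this point at least $m$ members of $\pi$ have a positive count, so $N(y)=0$ with probability at most $(1-\theta)^m$. By \eqref{add} some member has an infinite count, so $N(z\setminus y)<\infty$ with probability at most $\theta$. The mean over $y$ of the left-hand side of \eqref{step} thus exceeds $1/2$, and the claim follows.

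Apply the claim to $z=1$, then to $z\setminus y$, and so on. This gives a disjoint sequence $(y_n)$ with $\mathbb P(N(y_n)>0)>1/2$ for all $n$. On the other hand $Q_{y_n}\to I$ strongly, by Proposition \ref{cont} and \eqref{QF}. Hence $\mathbb P(N(y_n)>0)\to0$, a contradiction.
\end{proof}

Let $k$ be the range of $1_{\{N=1\}}$ and let $p_x$ be the restriction of $Q_{x'}$ to $k$. By \eqref{add}, $p_x$ is the projection onto the spectral subspace $\{N(x)=1,\ N(x')=0\}$. Thus $p_xk\subseteq h_x$, the map $x\mapsto p_x$ is additive, and $p_xv=(I-Q_x)v$ for $v\in k$. For $v\in k$ and a partition $\pi$ of $1$ put
\[
e_\pi(v)=\bigotimes_{y\in\pi}(\Omega+p_yv).
\]

\begin{proposition}\label{expo}
For every $v\in k$ the net $(e_\pi(v))$ converges in norm to a factorizable vector $e(v)$. These vectors are total in $h$, and
\begin{equation}\label{ee}
e(v)=e(p_xv)\otimes e(p_{x'}v),\qquad
\ip{e(v)}{e(w)}=\lim_\pi\prod_{y\in\pi}\big(1+\ip{p_yv}{p_yw}\big).
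\end{equation}
\end{proposition}

\begin{proof}
Expand the product defining $e_\pi(v)$. A term containing $m$ factors of the form $p_yv$ lies in the spectral subspace $\{N=m\}$, and the terms with $m=1$ add up to $v$. Applying this remark in each $h_y$, $y\in\pi$, we obtain for every refinement $\pi'$ of $\pi$
\[
\ip{e_\pi(v)}{e_{\pi'}(w)}=\prod_{y\in\pi}\big(1+\ip{p_yv}{p_yw}\big).
\]
It follows that
\[
\|e_{\pi'}(v)-e_\pi(v)\|^2=\|e_{\pi'}(v)\|^2-\|e_\pi(v)\|^2,\qquad\|e_\pi(v)\|^2\le\exp\|v\|^2 .
\]
Hence the net converges, and \eqref{ee} follows by passing to the limit. Since $\ip\Omega{e(v)}=1$, the vector $e(v)$ is nonzero, and so it is factorizable.

The same expansion shows that $e(cv)=\sum_mc^me_m(v)$ for $c\in\mathbb C$, where $e_m(v)$ is the component of $e(v)$ in $\{N=m\}$. Here $e_0(v)=\Omega$ and $e_1(v)=v$. Let $y_1,\dots,y_n$ be disjoint and let $v_j\in p_{y_j}k$. By \eqref{ee}, the vector $v_1\otimes\dots\otimes v_n$ is the coefficient of $c_1\cdots c_n$ in the entire function
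\[
e(c_1v_1+\dots+c_nv_n)=e(c_1v_1)\otimes\dots\otimes e(c_nv_n).
\]
It therefore belongs to the closed span $h_0$ of the vectors $e(v)$.

For a partition $\pi$ of $1$, the set $\{N=N_\pi=n\}$ is the set where $n$ members of $\pi$ have count $1$ and the others have count $0$. Its spectral subspace is the direct sum of the spaces $p_{y_1}k\otimes\dots\otimes p_{y_n}k$ over the $n$-element subsets of $\pi$, and so it is contained in $h_0$. Along a sequence of partitions these sets increase to $\{N=n\}$. Proposition \ref{finite} now gives $h_0=h$.
\end{proof}

The classification follows.

\begin{theorem}\label{main}
Let $\BA$ be a complete Boolean algebra of type I factors on a separable Hilbert space $h$, and let $(a_n)$ be the finite or countable family of its atoms. Then the factorizable vectors are total. Moreover there exist unit vectors $\Omega_n\in h_{a_n}$, a Hilbert space $k$, a countably additive projection valued measure $x\mapsto p_x$ from $\BA$ into $\B(k)$, and a unitary identification
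\[
h=\Big(\bigotimes_n(h_{a_n},\Omega_n)\Big)\otimes\Gamma(k)
\]
under which, for every $x\in\BA$,
\[
R(x)=\Big(\bigvee_{a_n\le x}\B(h_{a_n})\Big)\,\bar\otimes\,\big(\B(\Gamma(p_xk))\otimes I\big).
\]
\end{theorem}

\begin{proof}
Totality follows from Theorem \ref{exist} and Proposition \ref{expo}. Let $a=\bigvee_na_n$. Since $h=h_a\otimes h_{a'}$ and $R(x)=R(x\wedge a)\,\bar\otimes\,R(x\setminus a)$, it suffices to treat the cases $a=1$ and $a=0$.

Suppose that $a=1$ and let $z_n=\bigvee_{j>n}a_j$. The range of $Q_{z_n}$ is $h_{a_1}\otimes\dots\otimes h_{a_n}$, and $Q_{z_n}\to I$ by Proposition \ref{cont} and \eqref{QF}. Thus $h=\bigotimes_n(h_{a_n},\Omega)$. Every $x$ is the join of the atoms below it, which gives the formula for $R(x)$.

Suppose that $a=0$, and take $k$ and $p_x$ as above. Countable additivity follows from Proposition \ref{cont} and \eqref{QF}. By Proposition \ref{small} and \eqref{QF}, $\max_{y\in\pi}\|p_yv\|$ tends to $0$ along the net of partitions. Since $\sum_{y\in\pi}|\ip{p_yv}{p_yw}|\le\|v\|\|w\|$, formula \eqref{ee} becomes
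\[
\ip{e(v)}{e(w)}=\exp\ip vw .
\]
Sending $e(v)$ to the exponential vector of $v$ therefore defines a unitary from $h$ onto $\Gamma(k)$. As $Q_{x'}e(v)=e(p_xv)$, it maps $h_x$ onto $\Gamma(p_xk)$. By the first identity in \eqref{ee}, it transforms the decomposition $h_x\otimes h_{x'}$ into $\Gamma(p_xk)\otimes\Gamma(p_{x'}k)$.
\end{proof}

\section{Applications and examples}

The noise of a q.d.s.\ splits over finite unions of intervals, and in general this Boolean algebra is not contained in a complete one. Theorem \ref{local} still applies to it. We first determine when such a noise has a vacuum, and then express the answer in terms of the semigroup.

\subsection{$E_0$-semigroups of type III}

An \emph{$E_0$-semigroup} is a conservative q.d.s.\ $\alpha$ on $\B(H)$, with $H$ separable, which consists of $*$-endomorphisms. A \emph{unit} is a strongly continuous semigroup of isometries $U_t$ such that $\alpha_t(X)U_t=U_tX$ for all $X$. One says that $\alpha$ is of \emph{type III} when it has no unit.

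Call a finite union of intervals $[s,t)$, $0\le s<t\le\infty$, an \emph{elementary set}. The formulae
\[
R([s,\infty))=\alpha_s(\B(H)),\qquad R([s,t))=\alpha_s(\B(H))\cap\alpha_t(\B(H))'
\]
define a Boolean algebra of type I factors $R(y)$ on $H$, indexed by the elementary sets. Since $\alpha_t(X)\to X$ as $t\to0$, the factors $R([t,\infty))$ with $t>0$ generate $\B(H)$. For an open set $O\subseteq(0,\infty)$ put
\[
M(O)=\bigvee\{R([s,t)):(s,t)\subseteq O\}.
\]

Let $\beta_t=\alpha_t\otimes\alpha_t$, which is an $E_0$-semigroup on $\B(H\otimes H)$, and let $F$ be the exchange of the two copies of $H$. Then
\begin{equation}\label{flip}
F_{[s,\infty)}=\beta_s(F),\qquad F_{[s,t)}=\beta_s(F)\beta_t(F).
\end{equation}
In particular $F_{[s,t)}$ is strongly continuous in $s$ and $t$.

The spaces $\E_t=\{U\in\B(H):\alpha_t(X)U=UX\text{ for all }X\}$ form the product system of $\alpha$ (see \cite{Ar}). The Hilbert space $H_{[s,s+t)}$ is identified with $\E_t$, and its factorizable vectors are those called \emph{decomposable} in \cite{Ar}. We use the following theorem of Arveson (\cite{Ar}, Chapter 6): a product system whose fibres are spanned by decomposable vectors is isomorphic to a Fock product system, possibly with one-dimensional fibres, and in particular has a unit. The next lemma is a known consequence (see also \cite{Li}).

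\begin{lemma}\label{unit}
If $H_{[s,t)}$ contains a factorizable vector for some $s<t<\infty$, then $\alpha$ has a unit.
\end{lemma}

\begin{proof}
Let $D_r$ be the closed span of the decomposable vectors of $\E_r$. Factors and products of decomposable vectors are decomposable. Hence $D_r\ne0$ for all $r>0$, and $D_{r+r'}=D_r\otimes D_{r'}$. The projection onto the closed span of $D_rH$ decreases with $r$, so it is a Borel function of $r$. Thus $(D_r)$ is a measurable product subsystem, and Arveson's theorem applies to it.
\end{proof}

\begin{theorem}\label{III}
For an $E_0$-semigroup $\alpha$ the following conditions are equivalent:
\begin{itemize}
\item[\rm(i)] $\alpha$ is of type III,
\item[\rm(ii)] $S_{[0,t)}=0$ for every $t>0$,
\item[\rm(iii)] $M(O)$ is a factor of type III for some bounded open set $O$.
\end{itemize}
If they fail, then $S_{[0,t)}$ converges strongly to $I$ as $t\to0$.
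\end{theorem}

\begin{proof}
Suppose that (ii) fails. The projections $S_{[0,t)}$ increase as $t\downarrow0$, and their limit is nonzero. It commutes with $\beta_r(\B(H\otimes H))$ for every $r>0$, so it equals $I$. By Theorem \ref{local}, $H_{[0,t)}$ contains a factorizable vector when $t$ is small, and Lemma \ref{unit} shows that (i) fails.

Suppose next that $\alpha$ has a unit $(U_t)$. For $v\in H$ of norm one, the state defined by $U_tv$ is pure on $R(y)$ for every elementary $y\subseteq[0,t)$. Hence $U_tv\otimes U_tv$ is fixed by $S_{[0,t)}$, and (ii) fails.

To see that (iii) fails too, let $O\subseteq(0,t)$, and let $Q_y$ be the minimal projection of $R(y)$ which supports this state. Let $y$ run through the finite unions of intervals $[r,s)$ with $(r,s)\subseteq O$. Then $Q_y$ decreases to a projection $Q\in M(O)$, which is nonzero because it fixes $U_tv$. For $X\in R(y)$ we have $QXQ\in\mathbb CQ$, and by density the same holds for all $X\in M(O)$. Thus $M(O)$ has a minimal projection.

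It remains to show that (i) implies (iii). We begin by writing $H$ as an infinite tensor product. Let $t_0=\infty$ and let $\chi_0\in H$ be a unit vector. Suppose that a unit vector $\chi_{n-1}\in H_{[0,t_{n-1})}$ has been chosen. By \eqref{flip} and \eqref{purity}, its largest Schmidt coefficient with respect to $R([0,t))$ tends to $1$ as $t\to0$. We can therefore choose $0<t_n<\min(t_{n-1},1/n)$ and unit vectors
\[
\chi_n\in H_{[0,t_n)},\qquad\psi_n\in H_{J_n},\qquad J_n=[t_n,t_{n-1}),
\]
such that $\|\chi_{n-1}-\chi_n\otimes\psi_n\|\le2^{-n}$.

The vectors $\chi_n\otimes\psi_n\otimes\dots\otimes\psi_1$ converge to a unit vector $\psi\in H$. On $R([t_n,\infty))$ the state of $\psi$ is the state of $\psi_n\otimes\dots\otimes\psi_1$. Since these factors generate $\B(H)$, the map
\[
X_1\cdots X_n\psi\mapsto X_1\psi_1\otimes\dots\otimes X_n\psi_n\otimes\psi_{n+1}\otimes\cdots\qquad(X_j\in R(J_j))
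\]
extends to a unitary from $H$ onto $\bigotimes_n(H_{J_n},\psi_n)$.

Let $n\ge2$. By (i) and Lemma \ref{unit}, $H_{J_n}$ contains no factorizable vector. Theorem \ref{local} then provides an elementary set $y\subseteq J_n$ with $\gamma_\psi(y)<3/4$. The function $s\mapsto\gamma_\psi(y\cap[0,s))$ is continuous by \eqref{flip}, and it equals $1$ at $s=t_n$. Hence there is an elementary set $y_n\subseteq J_n$ with $\gamma_\psi(y_n)=3/4$. The eigenvalues $\lambda_{n1}\ge\lambda_{n2}\ge\cdots$ of the state of $\psi_n$ on $R(y_n)$ then satisfy
\begin{equation}\label{eig}
\tfrac34\le\lambda_{n1}\le\tfrac{\sqrt3}2,\qquad\lambda_{nj}\le\tfrac14\quad(j\ge2).
\end{equation}

Let $O$ be the union of the interiors of the sets $y_n$, $n\ge2$. Then $M(O)=\bigvee_{n\ge2}R(y_n)$ is the infinite tensor product of the type I factors $R(y_n)$ with respect to these states. By \cite{AW68}, Lemma 2.14, such a factor with $\inf_n\lambda_{n1}>0$ is of type III if and only if
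\[
\sum_{n,j}\lambda_{nj}\min\Big\{\Big|\frac{\lambda_{n1}}{\lambda_{nj}}-1\Big|^2,1\Big\}=\infty .
\]
By \eqref{eig} this series equals $\sum_n(1-\lambda_{n1})$, which diverges.
\end{proof}

Recall that $\alpha$ is of \emph{type I} when its product system is a Fock product system. This class has an analogous description.

\begin{corollary}
An $E_0$-semigroup is of type I if and only if the factors $R(y)$, $y\subseteq[0,1)$, acting on $H_{[0,1)}$, belong to a complete Boolean algebra of type I factors.
\end{corollary}

\begin{proof}
In a Fock product system the measurable subsets of $[0,1)$ provide such an algebra. Conversely, Theorem \ref{main} gives $D_1=\E_1$, in the notation of the proof of Lemma \ref{unit}. Hence $D_r=\E_r$ for all $r$, and Arveson's theorem applies.
\end{proof}

\subsection{Lindblad decompositions}

We say that a conservative q.d.s.\ $\T$ on $\B(h)$ has a \emph{Lindblad decomposition} if it satisfies the following condition.

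\medskip
\noindent{\bf L} -- \emph{There is a strongly continuous contraction semigroup $P(t)=e^{tG}$ in $h$ such that the map $X\mapsto\T_t(X)-P(t)^*XP(t)$ is completely positive for every $t\ge0$.}
\medskip

Every q.d.s.\ solving the equation associated with \eqref{lind} satisfies {\bf L}, by the integral form of that equation (\cite{CF}, Proposition 2.3). Conversely, differentiating at $t=0$ in {\bf L} shows that on the domain of the generator $\mathcal L$ the expression $\mathcal L(X)-G^*X-XG$, read as a form on $D(G)$, is completely positive in $X$. Davies \cite{Da79} obtained such a decomposition for semigroups with a pure invariant state. In \cite{SHW} the maps $X\mapsto P(t)^*XP(t)$ are called a no-event semigroup.

Let $F$ be the exchange operator on $h\otimes h$, and define
\begin{equation}\label{Z}
\Z_t(X)=\tfrac12\Big((\T_t\otimes\T_t)(X)+F\,(\T_t\otimes\T_t)(FX)\Big),\qquad X\in\B(h\otimes h).
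\end{equation}
If $\T_t(X)=\sum_iK_i^*XK_i$ is a Kraus representation, a direct computation gives
\begin{equation}\label{kraus}
\Z_t(X)=\sum_{i,j}K_{ij}^*XK_{ij},\qquad K_{ij}=\tfrac12(K_i\otimes K_j+K_j\otimes K_i).
\end{equation}
Thus $\Z_t$ is completely positive, and \eqref{Z} shows that it is a contraction.

By Bhat's theorem (\cite{Bh}; \cite{Ar}, Chapter 8), $\T$ has a \emph{dilation}. This is an $E_0$-semigroup $\alpha$ on $\B(H)$, with $H\supseteq h$ separable, such that the projection $p$ onto $h$ satisfies
\[
\alpha_t(p)\ge p,\qquad p\,\alpha_t(X)\,p=\T_t(X)\quad\text{for }X\in\B(h)=p\B(H)p .
\]

\begin{theorem}\label{qds}
Let $\T$ be a conservative q.d.s.\ and let $\alpha$ be any dilation of $\T$. For every $t>0$ the operators $(\Z_{t/2^n})^{2^n}(I)$ decrease to a limit $Y_t$ as $n\to\infty$. The following conditions are equivalent:
\begin{itemize}
\item[\rm(i)] $\T$ has a Lindblad decomposition,
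\item[\rm(ii)] there exist a nonzero positive operator $C\in\B(h\otimes h)$ and a constant $b\ge0$ such that $\Z_t(C)\ge C-btI$ for all $t\ge0$,
\item[\rm(iii)] $Y_t\ne0$ for some $t>0$,
\item[\rm(iv)] there is no bounded open set $O$ for which $M(O)$ is a factor of type III.
\end{itemize}
When they hold, $Y_t$ converges strongly to $I$ as $t\to0$.
\end{theorem}

\begin{proof}
Let $q=p\otimes p$. This projection commutes with the exchange operator of $H\otimes H$, and $\beta_t(q)\ge q$. By \eqref{flip} and \eqref{Z},
\[
\Z_t(X)=q\,\frac{I+F_{[0,t)}}2\,\beta_t(X)\,q .
\]
The operator $F_{[0,t)}$ commutes with $\beta_t(q)$, and $\beta_t(F_{[r,s)})=F_{[r+t,s+t)}$. By induction we obtain
\[
(\Z_{t/m})^m(I)=q\,S_\pi\,q,
\]
where $\pi$ is the partition of $[0,t)$ into $m$ equal intervals. These operators decrease along $m=2^n$. A vector fixed by the exchanges over all dyadic subintervals of $[0,t)$ is fixed by those over all subintervals, by continuity. Therefore
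\begin{equation}\label{Y}
Y_t=q\,S_{[0,t)}\,q .
\end{equation}
Theorem \ref{III} and \eqref{Y} now show that (iii) and (iv) are both equivalent to the existence of a unit for $\alpha$. They also give the last assertion.

Suppose that $\alpha$ has a unit $(U_t)$. Then $U_t^*p=U_t^*\alpha_t(p)p=pU_t^*p$, so the restrictions $P(t)$ of $U_t^*$ to $h$ form a strongly continuous contraction semigroup. The projection $U_tU_t^*$ commutes with $\alpha_t(\B(H))$, and
\[
\T_t(X)-P(t)^*XP(t)=p\,\alpha_t(X)(I-U_tU_t^*)\,p .
\]
The right-hand side is completely positive in $X$, so (i) holds.

Suppose that (i) holds. We can choose a Kraus representation of $\T_t$ with $K_1=P(t)$, so that $K_{11}=P(t)\otimes P(t)$ in \eqref{kraus}. Let $v\in D(G^*)$ be a unit vector and let $C$ be the projection onto $v\otimes v$. Since $\|P(t)^*v-v\|\le t\|G^*v\|$, we have
\[
\Z_t(C)\ge K_{11}^*CK_{11}\ge C-4t\|G^*v\|\,I .
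\]
This proves (ii).

Finally suppose that (ii) holds. Iterating the inequality, and using $\Z_s(I)\le I$, we find
\[
\|C\|\,(\Z_{t/m})^m(I)\ge(\Z_{t/m})^m(C)\ge C-btI .
\]
Hence $Y_t\ne0$ whenever $bt<\|C\|$, and (iii) holds.
\end{proof}

\subsection{Examples}

Suppose first that the generator \eqref{lind} is bounded. The map $t\mapsto\Z_t$ is then norm differentiable, and $Y_t=e^{t\mathcal G}(I)$, where $\mathcal G$ is its derivative at $0$. With $\tilde G=G\otimes I+I\otimes G$ and $\tilde L_\ell=(L_\ell\otimes I+I\otimes L_\ell)/\sqrt2$ we have
\[
\mathcal G(X)=\tilde G^*X+X\tilde G+\sum_\ell\tilde L_\ell^*X\tilde L_\ell .
\]
For a unit vector $u$ this gives
\[
-\frac d{dt}\Big|_{t=0}\ip{u\otimes u}{Y_t(u\otimes u)}=\sum_\ell\big(\|L_\ell u\|^2-|\ip u{L_\ell u}|^2\big).
\]
The right-hand side is the rate of jumps out of the state $u$. It is unchanged when scalars are added to the $L_\ell$. Thus $Y_t$ detects the no-event evolution without requiring a choice of $G$.

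At the other extreme are the type III $E_0$-semigroups of Powers \cite{Po} and Tsirelson \cite{Ts03}, each of which is its own dilation. For them $Y_t=0$ for all $t>0$, and the Boolean algebra of elementary sets has no factorizable vector. Completeness therefore cannot be omitted from Theorem \ref{exist}.

Theorem \ref{qds} decides whether a Lindblad decomposition exists. It does not assert that $\T$ is the minimal semigroup associated with it. The non-standard semigroups of \cite{SHW}, in which the system is restarted after an explosion, satisfy {\bf L} without being minimal. Once $G$ and $L_\ell$ are known, this remaining question is the conservativity problem studied in \cite{CF}.

\end{document}
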